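# Local uniformity of multiplicative functions and the logarithmic Chowla and Sarnak conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Liouville function, and every strongly aperiodic multiplicative function, is Gowers uniform of every order on almost all intervals of length $H$, however slowly $H$ tends to infinity. This proves the Fourier uniformity conjecture and its higher order versions. By theorems of Tao and Frantzikinakis, the logarithmically averaged Chowla, Sarnak and Elliott conjectures follow. We also prove Frantzikinakis's conjecture on correlations along Beatty sequences in all orders.

## 1. Introduction

All multiplicative functions are bounded by $1$ in modulus. Such a function $f$ is *strongly aperiodic* if, for every Dirichlet character $\chi$,
$$\inf_{|t|\le Y}\sum_{p\le Y}\frac{1-\operatorname{Re} f(p)\overline{\chi(p)}p^{-it}}{p}\to\infty\qquad(Y\to\infty).$$
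This holds for the Liouville function $\lambda$, the Möbius function $\mu$, and every real non-pretentious $f$ [12, Lemma C.1].

**Theorem 1.** Let $f$ be strongly aperiodic, and let $H=H(X)\le X$ tend to infinity. For every filtered nilmanifold $G/\Gamma$ and Lipschitz function $F:G/\Gamma\to\mathbb C$,
$$\int_X^{2X}\sup_{a\in\mathrm{poly}(G)}\Big|\sum_{x<n\le x+H}f(n)\overline{F(a(n)\Gamma)}\Big|\,dx=o(HX).$$
Consequently $\int_X^{2X}\|f\|_{U^k[x,x+H]}\,dx=o(X)$ for every $k$.

**Theorem 2.**

1. If $a_i\ge1$ and $b_i\ge 0$ are integers with $a_ib_j\ne a_jb_i$ for $i\neq j$, then
$$\sum_{n\le X}\frac{\lambda(a_1n+b_1)\cdots\lambda(a_kn+b_k)}n=o(\log X).$$
In particular, every sign pattern of length $k$ occurs in $\lambda$ with logarithmic density $2^{-k}$.
2. For every deterministic (zero topological entropy) sequence $u$, we have $\sum_{n\le X}\lambda(n)u(n)/n=o(\log X)$. The same holds for $\mu$.
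3. If $f_1,\dots,f_k$ are multiplicative, $f_1$ is strongly aperiodic, and $h_1,\dots,h_k\in\mathbb N$ are distinct, then $\sum_{n\le X}n^{-1}\prod_i f_i(n+h_i)=o(\log X)$.

**Theorem 3.** Let $\alpha_i>0$, $\beta_i\in\mathbb R$, and let $f_1,\dots,f_k$ be multiplicative. If $f_1$ is strongly aperiodic and $\alpha_1/\alpha_i\notin\mathbb Q$ for all $i\ge2$, then
$$\sum_{n\le X}\frac1n\prod_{i=1}^k f_i(\lfloor\alpha_in+\beta_i\rfloor)=o(\log X).$$
Consequently Frantzikinakis's conjecture [20, Conjecture 1.1] holds for every $k$.

### Previous results

For constant $F$, Theorem 1 is the Matomäki–Radziwiłł theorem [10, 12]. For $H\ge X^\theta$ it was proved for linear phases by Matomäki, Radziwiłł and Tao [13], and for all nilsequences by Matomäki, Radziwiłł, Tao, Teräväinen and Ziegler [14]. The latter paper reaches $H\ge\exp((\log X)^{5/8+\epsilon})$ for polynomial phases. For linear phases, the exponent $5/8$ was lowered to $1/2$ by Walsh [21] and to $2/5$ by Pilatte [16]. Under GRH, Walsh [22] reached $H\geq(\log X)^{\psi(X)}$ for any $\psi\to\infty$.

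The logarithmic Chowla conjecture was known for $k=2$ (Tao [17]) and for odd $k$ (Tao and Teräväinen [19]). The case $k=2$ was recently obtained with ordinary averages [15]. Every even $k\ge4$ was open, as was the logarithmic Sarnak conjecture. Teräväinen and Walker [20] proved the Beatty conjecture for $k=2$, and a bound $1-\eta$ for the normalized correlation when $k\geq 3$.

We do not prove Chowla's conjecture with ordinary averages.

### Method

We show that the correlation of $f$ with nilsequences on intervals of length $H$ near $x$ hardly drops when $x$ and $H$ are both multiplied by a large power $D$ of $H$. The losses are summable, so iterating brings us to the range of [14].

Let $g$ be a nilsequence on each short interval, and suppose that it correlates with $f$. Dividing by a large prime $p$ and multiplying by a prime $q\approx Dp$ moves $g$ to scale $Dx$, but the result is supported on multiples of $q$. We replace it by a combination of nilsequences, and must show that the errors for different sizes of $q$ are almost orthogonal.

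For primes much smaller than the interval length, this follows from Sections 3 and 4. Our primes, however, exceed $H$. We therefore use small primes to write $g\approx M^\ell v$, where $M$ averages dilations and $v$ lives on much longer intervals. Polynomial extrapolation then recovers the inner products after $\ell$ dilations from those after at most $0.99\ell$ dilations, where the intervals are still long.

Passing to larger scales is an idea of Walsh [21, 22], extended to nilsequences by the contagion lemma of [11]. Proposition 3.1 is a lossless relative of that lemma. The use of a high power of a short prime average comes from [10]. The comparison of two scales follows Hildebrand's and Elliott's approach to Lipschitz estimates for mean values. The extrapolation is a form of approximate inclusion–exclusion [8, 9].

## 2. The scaling theorem

Fix a filtered nilmanifold $G/\Gamma$ of degree $s$, with $G$ connected and simply connected. Write $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\dots\supseteq\mathfrak g_{s+1}=0$ for the filtration of its Lie algebra. Coordinates refer to an adapted Mal'cev basis [4]. Fix a Lipschitz function $F$ with $|F|\le1$. All constants may depend on these data. Choose an integer $C_0\geq 1$ with $\exp(C_0\mathbb Z^{\dim G})\subseteq\Gamma$.

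The group $\mathrm{poly}(G)$ consists of the maps $a(t)=\exp(\sum_{i=0}^s t^iX_i)$ with $X_i\in\mathfrak g_i$. It is preserved by real affine substitutions in $t$. Put $F_a(n)=F(a(n)\Gamma)$. For an interval $I$ of length $|I|$, define
$$\langle u,v\rangle_I=\frac1{|I|}\sum_{n\in I}u(n)\overline{v(n)},\qquad \|u\|_I=\sup_a|\langle u,F_a\rangle_I|.$$
Let $\mathcal C_I$ be the closed absolutely convex hull of the $F_a$ in $\mathbb C^{I\cap\mathbb Z}$. Given $x$ and $H$, put
$$I_z=\big(z,(1+H/x)z\big],\qquad S(x,H)=\int_x^{2x}\|f\|_{I_z}\frac{dz}z.$$

**Theorem 4.** There are constants $C,W_0$ with the following property. If $W\ge W_0$, $\log H\ge W^7$ and $\log x\ge W^7\log H$, then for every multiplicative $f$ there is $D\in[H^W,2H^W]$ with
$$S(Dx,DH)\ge S(x,H)-C(\log W)^{-1/6}.$$

### Conventions for Sections 3–6

If Theorem 4 fails, there is a sequence of counterexamples with $C,W\to\infty$. All objects may depend on the index of this sequence, and limits are taken along a fixed nonprincipal ultrafilter. Put
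$$T=H^{1/W},\qquad m=\lceil W^5\rceil,\qquad \ell=100m.$$
A quantity is *moderate* if its size is at most $T^{o(1)}$, and *negligible* if its size is at most $T^{-c}$ for some fixed $c>0$. We write $\approx$ and $\lesssim$ for equality and inequality up to a negligible additive error.

Since $\log T\ge(\log H)^{6/7}$ and $\ell\ll(\log H)^{5/7}$, the quantity $(\log H)^{O(\ell)}$ is moderate. We use two principles throughout.

* A positive quantity is either negligible or has moderate reciprocal.
* If a quantity is negligible for every sequence of choices of a parameter from prescribed sets, then its supremum is negligible. Indeed, choose a nearly worst parameter at each index. Hence moderately many such errors have negligible sum.

**Lemma 2.1.** Let $L\geq2$. On an interval of length at most $L$, the functions $F_a$ have an $L^{-1}$-net of size $L^{O(1)}$ in the supremum norm.

*Proof.* Translate the interval into $[0,L+1]$. Multiplying $a$ on the right by $\exp(\sum t^iR_i)$, with $R_i\in\mathfrak g_i\cap C_0\mathbb Z^{\dim G}$, does not change $F_a$. Working successively modulo $\mathfrak g_2,\mathfrak g_3,\dots$, we can thus make all coefficients of $\log a$ bounded. Now round them to multiples of $L^{-C'}$ for a large constant $C'$. ∎

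## 3. Restricting nilsequences to multiples of a prime

Put $C_1=1+\sum_{i\ge1}\dim\mathfrak g_i$.

**Proposition 3.1.** Let $\mathcal Q$ be a set of primes in $[Q,2Q]$, with $Q\ge T$ and $Q/|\mathcal Q|$ moderate. Let $E\ge1$, and let $I$ have length $L\ge QE^{C_1}T$, with $\log L$ moderate. Let $(c,e,a)$ be a finitely supported random triple, where $|c|\le1$, the number $e\le E$ is $1$ or a prime, and $a\in\mathrm{poly}(G)$. Put
$$u(n)=\mathbb E\,c\,e1_{e\mid n}F_a(n),\qquad u_q(n)=\mathbb E\,1_{e\ne q}\,c\,e1_{e\mid n}F_a(qn).$$
Then $\mathbb E_{q\in\mathcal Q}\|u_q\|_{I/q}\lesssim\|u\|_I$.

### 3.1. Factorizations

We use a version of the irrational sequences of [5]. In this subsection $G$ may be replaced by any bounded power of $G$. Every modulus $d$ that occurs satisfies $L/d\ge T/2$. Fix $t_0\in I$.

Call $\varepsilon\in\mathrm{poly}(G)$ *smooth* if $\sup_{t\in I}|\log\varepsilon(t)|$ is moderate. Call $\gamma\in\mathrm{poly}(G)$ *$d$-rational* if the coefficients of $\log\gamma(dt)$ are rational with a moderate common denominator. By the Baker–Campbell–Hausdorff formula, each class is a group.

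A *subfiltration* $\mathfrak h$ consists of rational subspaces $\mathfrak h_0=\mathfrak h_1\supseteq\mathfrak h_2\supseteq\cdots$ of moderate height, with $\mathfrak h_i\subseteq\mathfrak g_i$ and $[\mathfrak h_i,\mathfrak h_j]\subseteq\mathfrak h_{i+j}$. Put $\dim\mathfrak h=\sum_{i\ge1}\dim\mathfrak h_i$. A *$d$-factorization of $a$ through $\mathfrak h$* is an identity
$$a=\varepsilon a'\gamma,\qquad a'(t)=\exp\Big(\sum_i t^iX_i\Big),\quad X_i\in\mathfrak h_i,$$
with $\varepsilon$ smooth and $\gamma$ $d$-rational.

A *character of level $i\ge1$* is a rational linear functional $\xi$ of moderate height that is nonzero on $\mathfrak h_i$ and vanishes on
$$\mathfrak h_{i+1}+\sum_{0<j<i}[\mathfrak h_j,\mathfrak h_{i-j}].$$
Its *value* is $\xi(X_i)$. The value is additive under multiplication of sequences $a'$, and is unchanged by translating $t$. The character, or its value, is *$d$-major* if
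$$\xi(X_i)=\rho+\sigma,\qquad \rho\in(kd^i)^{-1}\mathbb Z,\quad|\sigma|\le T^{o(1)}L^{-i},\tag{3.1}$$
for some moderate positive integer $k$. The factorization is *$d$-irrational* if no character is $d$-major. A $d$-factorization is also a $de$-factorization, and $d$-major implies $de$-major.

**Reduction.** Suppose (3.1) holds, taking $\rho$ to be the nearest point of $(kd^i)^{-1}\mathbb Z$. Choose a rational $X\in\mathfrak h_i$ of moderate height with $\xi(X)=1$, and write
$$a'(t)=\exp\big(\sigma(t-t_0)^iX\big)\,a''(t)\,\exp\big(\rho t^iX\big).$$
When $i=1$, also move the fractional part of the remaining constant $\xi(\log a'')$ into the left factor, and its integer part into the right factor.

This gives a $d$-factorization in which $\mathfrak h_i$ is replaced by $\mathfrak h_i\cap\ker\xi$. The value of each character of $\mathfrak h$ changes by a $d$-major number. After boundedly many reductions, any $d$-factorization becomes $d$-irrational.

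**Lemma 3.2.** If $a$ has a $d$-irrational $d$-factorization through $\mathfrak h$, and any $d$-factorization through $\mathfrak k$, then $\dim\mathfrak h\le\dim\mathfrak k$.

*Proof.* Translate by a multiple of $d$ so that $0\in I$. The two middle factors satisfy $a'=\varepsilon a''\gamma$, with $\varepsilon$ smooth and $\gamma$ $d$-rational.

Write each of $a'(0)$ and $a''(0)$, in its own group, as a moderate element times a lattice element. Absorbing these into the outer factors, we may assume that $a'(0)=a''(0)=1$. Then $\gamma(0)=\varepsilon(0)^{-1}$ is rational of moderate height. Conjugating $a''$ and $\mathfrak k$ by it, we may also assume that $\varepsilon(0)=\gamma(0)=1$.

Suppose that $\log\varepsilon$ and $\log\gamma$ vanish to order at least $i\ge1$ at $0$. Let $Y$ and $R$ be their coefficients of $t^i$. Comparing coefficients gives $Y+R\in\mathfrak h_i+\mathfrak k_i$. We have $|Y|\le T^{o(1)}L^{-i}$, while $d^iR$ has moderate denominator. Since $L/d\ge T/2$, any integer functional of moderate height that vanishes on $\mathfrak h_i+\mathfrak k_i$ must vanish on both $R$ and $Y$. So both lie in $\mathfrak h_i+\mathfrak k_i$.

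Split $Y=Y'+Y''$ and $R=R'+R''$ accordingly, by a rational linear map of moderate height. Replace $a'$ and $a''$ by
$$\exp(-t^iY')\,a'\exp(-t^iR')\qquad\text{and}\qquad \exp(t^iY'')\,a''\exp(t^iR'').$$
The new $\log\varepsilon$ and $\log\gamma$ vanish to order at least $i+1$, and $a'$ is still irrational. After $s$ steps we have $a'=a''$.

The coefficients of $\log a'$ now lie in $\mathfrak l_i=\mathfrak h_i\cap\mathfrak k_i$. No character has value zero, so
$$\mathfrak h_i=\mathfrak l_i+\mathfrak h_{i+1}+\sum_{0<j<i}[\mathfrak h_j,\mathfrak h_{i-j}].$$
Upward induction gives $\mathfrak h_i=\mathfrak l_i+\mathfrak h_{i+1}$. Downward induction then gives $\mathfrak h_i=\mathfrak l_i\subseteq\mathfrak k_i$. ∎

Let $q\ge T$ be prime. Call $a$ *$(d,q)$-stable* if it has a $d$-factorization that is $dq$-irrational. Coordinate projections of a stable tuple are stable, because characters pull back to characters.

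**Lemma 3.3.**

1. Suppose that $a$ is $(de,q)$-stable and $q\nmid e$. Then, in every $d$-factorization of $a$, every $dq$-major character is $d$-major. In particular, $a$ is $(d,q)$-stable.
2. If $a$ is $(d,q)$-stable and $\Theta$ is a fixed Lipschitz function, then the averages of $\Theta(a(n)\Gamma)$ over $I\cap d\mathbb Z$ and over $I\cap dq\mathbb Z$ differ negligibly.

*Proof.* (1) Suppose that $\xi$ is $dq$-major but not $d$-major. Then it is not $de$-major. Otherwise its two rational approximations would coincide, since $L\ge deqT/2$, and coprimality of $e$ and $q$ would make it $d$-major.

Reduce at modulus $de$ to get a $de$-irrational factorization through some $\mathfrak h'$. The value of $\xi$ changes by a $de$-major number, so it is now nonzero and $deq$-major. Thus $\xi$ is a character of $\mathfrak h'$. One reduction at modulus $deq$ gives a factorization through some $\mathfrak h''$ of smaller dimension.

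Let $\mathfrak k$ be the subfiltration that witnesses stability. Lemma 3.2, at the moduli $de$ and $deq$, gives $\dim\mathfrak h'\le\dim\mathfrak k\le\dim\mathfrak h''$. This is a contradiction.

(2) We use the quantitative Leibman theorem [4, Theorem 2.9]. It states that if a polynomial orbit $b(n)$ of length $N$, on a nilmanifold with a $K$-rational Mal'cev basis, is not $K^{-1}$-equidistributed, then there is a nontrivial horizontal character $\xi$ of height $K^{O(1)}$ with $\|\xi\circ b\|_{C^\infty[N]}\le K^{O(1)}$.

Let $a=\varepsilon a'\gamma$ witness stability, and let $K$ be moderate. The sequence $\gamma(dn)\Gamma$ has a moderate period $k$, which is coprime to $q$. Split $I$ into moderately many equal intervals, on each of which $\varepsilon$ is constant to within $1/K$. Split further according to the class of $n/d$ modulo $k$. Each piece takes the same proportion of $I\cap d\mathbb Z$ and of $I\cap dq\mathbb Z$, up to a negligible error.

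On a piece, $\gamma\Gamma=\gamma_0\Gamma$ with $\gamma_0$ rational of moderate height. Up to $O(1/K)$, we are therefore averaging a single function along $\gamma_0^{-1}a'\gamma_0$, on the subnilmanifold belonging to $\gamma_0^{-1}\exp(\mathfrak h_1)\gamma_0$. The Mal'cev basis and the Lipschitz norm have moderate bounds [4, Appendix A]. The two averages are over progressions of steps $Z=dk$ and $Z=dqk$.

Suppose that one of them differs from the Haar integral by more than $1/K$. The theorem gives a horizontal character $\xi$, which we conjugate back to $\mathfrak h$. Let $i$ be maximal with $\xi(\mathfrak h_i)\ne0$. Then $\xi$ is a character of level $i$, and the leading coefficient of $\xi\circ a'$ satisfies
$$\|i!\,Z^i\xi(X_i)\|_{\mathbb R/\mathbb Z}\le T^{o(1)}(Z/L)^i.$$
So $\xi$ is $dq$-major, a contradiction. Hence the two original averages differ by $O(1/K)$ for every moderate $K$. ∎

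**Lemma 3.4.** Suppose we are given moderately many pairs $(e,a)$, with $e\le E^{C_1}$ and $a\in\mathrm{poly}(G^r)$, $r\le C_1$. Let $1/\delta$ be moderate. After discarding a proportion at most $\delta$ of $\mathcal Q$, every such $a$ is $(e,q)$-stable for every remaining $q$.

*Proof.* We first recall a form of Vinogradov's lemma. Let $K\geq 2$ be moderate and $\beta$ negligible. If $\|q^i\theta\|_{\mathbb R/\mathbb Z}\le\beta$ for at least $Q/K$ positive integers $q\le2Q$, then
$$\|k'\theta\|_{\mathbb R/\mathbb Z}\le K^{O(1)}\beta Q^{-i}\quad\text{for some }1\le k'\le K^{O(1)}.\tag{3.2}$$
Indeed, the Erdős–Turán and Weyl inequalities give $k'\theta\equiv\vartheta\pmod 1$ with $|\vartheta|\le K^{O(1)}Q^{-i}$. By pigeonholing, two of our integers $q,q'$, at distance at least $QK^{-O(1)}$, give the same nearest integer to $\vartheta q^i$ and $\vartheta q'^i$. Then $|\vartheta||q-q'|^i\le2k'\beta$, which proves (3.2).

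A reduction at modulus $e$ is determined by the data $(i,\xi,X,k)$. For dyadic $K$, consider all sequences obtained from our pairs by at most $C_1^2$ applications of the reduction formula, with data of height at most $K$. Consider all numbers $\theta=ke^i\xi(X_i)$ formed from them, with $k$ and $\xi$ again of height at most $K$. Once $K$ exceeds the number of pairs, there are at most $K^{C'}$ resulting triples $(e,i,\theta)$, for a constant $C'$.

Call a triple *popular* if
$$\|q^i\theta\|_{\mathbb R/\mathbb Z}\le K(2eQ/L)^i$$
for a proportion at least $K^{-C'-1}$ of $\mathcal Q$. Fix a moderate $K_0$ that exceeds the number of pairs, $2/\delta$ and $Q/|\mathcal Q|$. For every dyadic $K\ge K_0$, discard the primes that satisfy this inequality for an unpopular triple. The discarded proportion is at most $\sum_K 1/K\le\delta$.

Now reduce $a$ until it is $e$-irrational. If a character were $eq$-major for a remaining $q$, it would give a popular triple for some moderate $K$. By (3.2) it would be $e$-major, which is impossible. ∎

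### 3.2. Proof of Proposition 3.1

Let $1/\delta$ be moderate. Replace the law of $(c,e,a)$ by the empirical law of $N=\lceil\delta^{-2}\log^2L\rceil$ independent samples $(c_j,e_j,a_j)$. Each sample contributes $O(1)$ to each relevant inner product. By Lemma 2.1, Hoeffding's inequality and a union bound, we can choose the samples so that $\|u\|_I$ and all the $\|u_q\|_{I/q}$ change by $O(\delta)$.

Apply Lemma 3.4 to all tuples $(a_{j_1},\dots,a_{j_r})$ with $r\le C_1$, using the moduli $e_{j_1}\cdots e_{j_r}$. Also discard the primes $e_j$. Fix a remaining $q$ and any $b\in\mathrm{poly}(G)$.

**Claim.** There is $\tilde b\in\mathrm{poly}(G)$ with $\tilde b\Gamma=b\Gamma$ on $q\mathbb Z$, such that $(a_j,\tilde b)$ is $(e_j,q)$-stable for every $j$.

Given the claim, Lemma 3.3(2) gives $\langle u_q,F_b(q\,\cdot)\rangle_{I/q}\approx\langle u,F_{\tilde b}\rangle_I$. Hence $\|u_q\|_{I/q}\lesssim\|u\|_I$ for all remaining $q$. This proves the proposition with error $O(\delta)$, which suffices because $1/\delta$ was an arbitrary moderate number.

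To prove the claim, define a *presentation* to consist of:

* indices $j_1,\dots,j_r$;
* a sequence $\tilde b$ with $\tilde b\Gamma=b\Gamma$ on $q\mathbb Z$;
* an $(e_{j_1}\cdots e_{j_r})$-factorization of $(a_{j_1},\dots,a_{j_r},\tilde b)$ through some $\mathfrak h$.

Its *fibre dimension* is $\phi=\sum_{i\ge1}\dim\mathfrak n_i$, where $\mathfrak n_i=\mathfrak h_i\cap(0\times\mathfrak g)$. Among presentations with $r+\phi<C_1$, choose one with minimal $\phi$. The trivial presentation with $r=0$ qualifies.

Given $j$, insert $a_j$ as a new coordinate before $\tilde b$, carrying the full filtration of $\mathfrak g$. Put $e=e_{j_1}\cdots e_{j_r}e_j$, and reduce until the factorization is $e$-irrational. The fibre dimension does not increase. We show that this factorization is $eq$-irrational. Suppose that $\xi$ is an $eq$-major character of level $i$.

*Case 1: $\xi$ vanishes on $\mathfrak n_i$.* Then $\xi$ descends to a character of the projected factorization of $(a_{j_1},\dots,a_{j_r},a_j)$. That character is $eq$-major but not $e$-major. Since this tuple is $(e,q)$-stable, we contradict Lemma 3.3(1).

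*Case 2: $\xi$ does not vanish on $\mathfrak n_i$.* Reduce at modulus $eq$, using $X\in\mathfrak n_i$. This lowers the fibre dimension and changes only the last coordinate. The last coordinate $\gamma$ of the rational factor is now $eq$-rational. For moderate $k$,
$$\frac1{k(eq)^h}\mathbb Z=\frac1{ke^h}\mathbb Z+\frac{C_0}{q^h}\mathbb Z\qquad(0\le h\le s).$$
Split the coefficients of $\log\gamma$ in this way. Remove the exponential of the first part on the left, and that of the second part on the right. What remains is $eq$-rational and takes values one step deeper in the filtration of $G$. Repeating gives $\gamma=\gamma_1\gamma_2$, where $\gamma_1$ is $e$-rational and $\gamma_2(q\mathbb Z)\subseteq\Gamma$.

Replacing $\tilde b$ by $\tilde b\gamma_2^{-1}$ now gives a presentation with $r+1$ indices and fibre dimension below $\phi$. This contradicts minimality.

So the whole tuple is $(e,q)$-stable, and hence so is $(a_j,\tilde b)$. By Lemma 3.3(1), this pair is $(e_j,q)$-stable. ∎

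## 4. Dilation operators

Let $\Omega=\{(z,n):z>0,\ n\in I_z\cap\mathbb Z\}$, with the measure
$$\int u=\int_0^\infty\frac1{|I_z|}\sum_{n\in I_z}u(z,n)\,\frac{dz}z.$$
For a function of $n$ alone, this integral equals $\sum_n u(n)/n$. Thus a range $z\asymp y$, with $y\geq 1$, has measure $O(1)$, even when its intervals have length less than $1$. From now on $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Omega)$, and $u\approx v$ means that $\|u-v\|$ is negligible.

A *field* is a function on $\Omega$ that is a step function of $z$ and is supported in $xH^{-W^6}\le z\le xH^{W^6}$. This range has moderate measure, and $z=x^{1+o(1)}$ throughout it. All our constructions stay within it.

The *width* of $u$ is $\inf\{|I_z|:u(z,\cdot)\ne0\}$. Let $\mathcal S$ be the absolutely convex set of fields with $u(z,\cdot)\in\mathcal C_{I_z}$ for every $z$.

Define
$$U_du(z,n)=u(dz,dn),\qquad V_du(z,n)=d1_{d\mid n}\,u(z/d,n/d).$$
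Then $V_d=U_d^*$, and $U_d$ preserves $\mathcal S$. For distinct primes $p,q$ we have $U_qV_p=V_pU_q$, while $U_pV_p=p$.

Put $P_j=\exp(j/\ell)$. For $T\le P_j\le H^{W^3}$, let the *block* $\mathcal P_j$ be the set of primes in $(P_j,P_{j+1}]$. Here $j\le(\log H)^3$, and the prime number theorem with its classical error term gives $|\mathcal P_j|\asymp P_j/j$. Write $f(p)=|f(p)|\chi_p$ with $|\chi_p|=1$, and set
$$M_j=\mathbb E_{p\in\mathcal P_j}\overline{\chi_p}\,U_p,\qquad \nu_j(n)=\mathbb E_{p\in\mathcal P_j}\,p1_{p\mid n}.$$
The operators $M_j$ commute and preserve $\mathcal S$. The relations above give
$$\langle M_i^*u,M_j^*v\rangle=\langle M_ju,M_iv\rangle\quad(i\ne j),\qquad \|M_j^*u\|^2\le\|M_ju\|^2+O(j)\|u\|^2.\tag{4.1}$$

**Lemma 4.1.** Let $d\le H^{W^6}$ be a product of $r\le\ell$ independent random primes, each uniform in some block. If $g,h\in\mathcal S$ and $g$ has width at least $T$, then
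$$\mathbb E\langle U_dg,U_dh\rangle\approx\langle g,h\rangle.$$

*Proof.* Conditioning $d$ to be squarefree costs a negligible error. With this conditioning, put $\nu(n)=\mathbb E\,d1_{d\mid n}$. We must show that $\int(\nu-1)g\bar h\approx0$.

Let $\mathbf E$ denote the mean in $n$ over a full period. If the blocks are $\mathcal P_{j_1},\dots,\mathcal P_{j_r}$, then $\nu\le2\prod_i\nu_{j_i}$. Also $\nu_j\ll j\sum_{p\in\mathcal P_j}1_{p\mid n}$, and the $k$th moment of this last sum is at most $k^k$. By Hölder's inequality, each fixed moment of $\nu$ is at most $(\log H)^{O(\ell)}$, hence moderate.

By Lemma 2.1 there is a fixed integer $k$ such that the products $F_a\overline{F_b}$ on $\{1,\dots,L_0\}$ have an $O(1/L_0)$-net $\mathcal F$ of size at most $L_0^{k-1}$. Take $L_0=\lfloor T^{1/2k}\rfloor$ and put
$$\Xi(n)=\max_{\psi\in\mathcal F}\Big|\frac1{L_0}\sum_{t\le L_0}(\nu(n+t)-1)\psi(t)\Big|.$$

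Consider $\mathbf E\prod_{i\le2k}(\nu(n+t_i)-1)$ when $t_1$ differs from all the other $t_i$. Expand it, with independent copies $d_i$ of $d$, into terms
$$\pm\,\mathbf E\,(d_11_{d_1\mid n+t_1}-1)\prod_{i\in B}d_i1_{d_i\mid n+t_i},\qquad B\subseteq\{2,\dots,2k\}.$$
If $d_1$ is coprime to all the $d_i$ with $i\in B$, the term vanishes. Given those $d_i$, the contrary event has probability at most $T^{-1/2}$. On that event the condition $d_1\mid n+t_1$ is incompatible with the others, since $0<|t_1-t_i|<T$, so only the summand $-1$ contributes. The total is therefore at most $T^{-1/2+o(1)}$.

Only $O(L_0^k)$ tuples $(t_i)$ have no entry occurring exactly once. Hence
$$\mathbf E\,\Xi^{2k}\le T^{o(1)}L_0^{k-1}\big(L_0^{-k}+T^{-1/2}\big)\approx0.$$
All moduli and coefficients in these moment computations are $x^{o(1)}$. So the same bounds hold on every dyadic range of $n$ in our support.

Finally, average the sum over each $I_z$ over shifts $t\le L_0$, and use convexity. Including the errors from the net and from the endpoints, we obtain
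$$\Big|\int(\nu-1)g\bar h\Big|\ll\sum_n\frac{\Xi(n)+(L_0^{-1}+L_0/T)(1+\nu(n))}{n}\approx0,$$
where the sum covers moderately many dyadic ranges. ∎

For products as in Lemma 4.1, Jensen's inequality now gives
$$\|M_{j_1}\cdots M_{j_r}u\|\lesssim\|u\|\tag{4.2}$$
whenever $u$ is a moderate multiple of an element of $\mathcal S$ and has width at least $T$. No condition is imposed on the width of the resulting field.

The adjoint $M_j^*$ does not preserve $\mathcal S$. The next proposition supplies a substitute that does. Put $C_2=C_1+2$.

**Proposition 4.2.** Let $A=M_i$. To each $g\in\mathcal S$ of width at least $T$ one can assign $A^\sharp g\in\mathcal S$, vanishing on every fibre $\{z\}\times I_z$ on which $A^*g$ vanishes, so that the following hold. Let $B=M_j$, where $j=i$ is allowed, and put $R=\min(P_i,P_j)^{C_2}$.

* **(a)** $\langle A^\sharp g,h\rangle\approx\langle g,Ah\rangle$ for all $h\in\mathcal S$.
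* **(b)** If $g,h\in\mathcal S$ have width at least $R$, then $\langle A^\sharp g,B^\sharp h\rangle\approx\langle Bg,Ah\rangle$.
* **(c)** If $g$ has width at least $2P_jR$, then $BA^\sharp g\approx A^\sharp Bg$.

*Proof.* (a) Fix $z$ such that $u=(A^*g)(z,\cdot)$ is nonzero, and put $I=I_z$. Then $|I|\ge P_iT$. For $h\in\mathcal C_I$, Proposition 3.1 with $E=1$ gives
$$|\langle u,h\rangle_I|\le\mathbb E_{p\in\mathcal P_i}\|h(p\,\cdot)\|_{I/p}\lesssim\|h\|_I=\max_{v\in\mathcal C_I}\operatorname{Re}\langle v,h\rangle_I.$$
Thus $\max_h\min_v\operatorname{Re}\langle u-v,h\rangle_I\lesssim0$, with both variables ranging over $\mathcal C_I$. By the minimax theorem, some $v\in\mathcal C_I$ has $\|u-v\|_I\approx0$. Define $(A^\sharp g)(z,\cdot)$ to be a minimizer of $\|u-v\|_I$, chosen as a step function of $z$. Then
$$\sup_z\|(A^*g-A^\sharp g)(z,\cdot)\|_{I_z}\approx0,\tag{4.3}$$
and (a) follows.

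(b) By symmetry, assume that $i\le j$. Apply Proposition 3.1 to $\frac12(A^*g-A^\sharp g)(z,\cdot)$, with $E=2P_i$ and $\mathcal Q=\mathcal P_j$. Its length hypothesis holds whenever $h(z/q,\cdot)\ne0$ for some $q\in\mathcal P_j$, and its right side is negligible by (4.3). Pair the restriction to multiples of $q$ with $\chi_qh(z/q,\cdot)$, average over $q$, and integrate in $z$. This gives
$$\langle BA^\sharp g,h\rangle\approx\mathbb E_{p\in\mathcal P_i,\,q\in\mathcal P_j}1_{p\ne q}\,\chi_p\overline{\chi_q}\langle V_pU_qg,h\rangle\approx\langle Bg,Ah\rangle.$$
By (a), the left side is $\approx\langle A^\sharp g,B^\sharp h\rangle$.

(c) Let $h=\frac12(BA^\sharp g-A^\sharp Bg)\in\mathcal S$. By the last display and (a),
$$\langle BA^\sharp g,h\rangle\approx\langle Bg,Ah\rangle\approx\langle A^\sharp Bg,h\rangle.$$
Hence $\|h\|^2\approx0$. ∎

Let $u=\sum c_kg_k$, where the $g_k\in\mathcal S$ have width at least $T$ and $\sum|c_k|$ is moderate. Put $v=\sum c_kA^\sharp g_k$. By (a) and (4.2),
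$$\|v\|^2\approx\langle u,Av\rangle,\qquad |\langle u,Av\rangle|\lesssim\|u\|\,\|v\|.$$
So, up to negligible errors, $A^\sharp$ extends to a well-defined linear map on such $u$, and
$$\|A^\sharp u\|\lesssim\|u\|.\tag{4.4}$$
By (4.2) and (4.4), errors only add when we compose these operators. We may therefore use (a)–(c) moderately many times.

## 5. Deconvolution and extrapolation

In this section $M=M_j$ belongs to a block with $P=P_j\le H^{1/\sqrt W}$.

**Lemma 5.1.** Let $g\in\mathcal S$ be supported in $x\le z\le2x$. There is $v\in2^{10m}\mathcal S$, supported on $z\asymp P^\ell x$, with
$$\|g-M^\ell v\|^2\lesssim101\big(\|g\|^2-\|Mg\|^2\big).$$

*Proof.* Put $N=MM^\sharp$. Each application of $M$ or $M^\sharp$ moves $\log z$ by $\mp\log P+O(1/\ell)$. All fields below therefore have width $\gg H$, so Proposition 4.2 applies to them.

By (a), $N$ is self-adjoint up to negligible errors. By (a) and (b), $\langle Ng,g\rangle\approx\|Mg\|^2$. By (c), $M^\ell(M^\sharp)^\ell u\approx N^\ell u$ for each field $u=N^rg$ with $r=O(\ell)$.

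For nonnegative integers $a,b=O(\ell)$ we have
$$\operatorname{Re}\langle N^a(1-N)^bg,g\rangle\gtrsim0.\tag{5.1}$$
Indeed, put $h=N^{\lfloor a/2\rfloor}(1-N)^{\lfloor b/2\rfloor}g$. Up to a negligible error, the inner product is one of
$$\|h\|^2,\qquad\|M^\sharp h\|^2,\qquad\|h\|^2-\|M^\sharp h\|^2,\qquad\|M^\sharp h\|^2-\|MM^\sharp h\|^2,$$
and (4.2) and (4.4) apply.

Let $b_i(t)=\binom{101m}{i}t^{101m-i}(1-t)^i$ and $\psi=\sum_{i\le m}b_i$. Then $\psi(t)=t^\ell\psi_0(t)$, where the absolute values of the coefficients of $\psi_0$ sum to at most
$$2^m\sum_{i\le m}\binom{101m}i\le(202e)^m\le2^{10m}.$$
Put $v=(M^\sharp)^\ell\psi_0(N)g$, expanded monomial by monomial. Then $v\in2^{10m}\mathcal S$ and $M^\ell v\approx\psi(N)g$.

Since $\sum_i b_i=1$ and $\sum_i ib_i=101m(1-t)$,
$$101(1-t)-(1-\psi)^2=\sum_i\Big(\frac im-1_{i>m}\Big)b_i+\psi(1-\psi).$$
The right side is a nonnegative combination of the polynomials $t^a(1-t)^b$, with moderate total weight. By (5.1),
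$$\|g-\psi(N)g\|^2\lesssim101\operatorname{Re}\langle(1-N)g,g\rangle,$$
as required. ∎

**Lemma 5.2.** There are real numbers $c_0,\dots,c_{99m}$, depending only on $m$, with $\sum|c_r|\le3^\ell$ and the following property. If $u,u'\in\mathcal S$ are supported on a range $z\asymp y$ and have width at least $3TP^{99m}$, then
$$\langle M^\ell u,M^\ell u'\rangle=\sum_{r=0}^{99m}c_r\langle M^ru,M^ru'\rangle+O(2^{-40m}).$$

The fields on the left may have width far below $1$.

*Proof.* Let $B=\{49m+1,\dots,50m\}$ and
$$\pi(k)=\prod_{1\le i\le\ell,\ i\notin B}(1-k/i).$$
This polynomial has degree $99m$, satisfies $\pi(0)=1$, and vanishes on $\{1,\dots,\ell\}\setminus B$. For $k\in B$,
$$|\pi(k)|=\binom\ell k^{-1}\prod_{i\in B\setminus\{k\}}\frac i{|i-k|}\le2^{-49m}\frac{(100m)^{m-1}}{(m-1)!}\le2^{-49m}(100e)^m\le2^{-40m}.$$
Newton's formula in the variable $\ell-k$ gives
$$\pi(k)=\sum_{r\le99m}c_r\binom{\ell-k}r\Big/\binom\ell r,\qquad|c_r|\le2^r\binom\ell r.$$

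Fix $(z,n)$. Let $p_1,\dots,p_\ell$ be independent and uniform in the block, and put $d=\prod p_i$. Define
$$Y=u(dz,dn)\prod_i\overline{\chi_{p_i}},$$
and define $Y'$ in the same way from $u'$. Let $Y=\sum_{\Lambda}Y_\Lambda$ be the orthogonal Hoeffding decomposition. Thus $Y_\Lambda$ depends only on the $p_i$ with $i\in\Lambda$, and has mean zero in each of them.

Let $\mathbb E_R$ denote averaging over the $p_i$ with $i\in R$. If $|R|=r$, then
$$\kappa_r:=\mathbb E\big[\mathbb E_RY\cdot\overline{\mathbb E_RY'}\big]=\sum_{\Lambda\cap R=\emptyset}\mathbb E\,Y_\Lambda\overline{Y'_\Lambda}.$$
By symmetry this depends only on $r$. A uniformly random $r$-set avoids a given $k$-set with probability $\binom{\ell-k}r/\binom\ell r$. Averaging over $R$ and using Cauchy–Schwarz, we get
$$\sum_rc_r\kappa_r=\sum_\Lambda\pi(|\Lambda|)\,\mathbb E\,Y_\Lambda\overline{Y'_\Lambda}=\mathbb EY\cdot\overline{\mathbb EY'}+O(2^{-40m}).$$

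Integrate over $(z,n)$. The support has measure $O(1)$, and $\mathbb EY=M^\ell u(z,n)$. Moreover,
$$\int\kappa_r=\mathbb E\langle U_{d'}M^ru,U_{d'}M^ru'\rangle,$$
where $d'$ is a product of $\ell-r$ independent primes from the block. Since $M^ru$ has width at least $T$, Lemma 4.1 shows that this is $\approx\langle M^ru,M^ru'\rangle$. The negligible errors are absorbed because $3^\ell2^{40m}$ is moderate. ∎

## 6. Proof of Theorem 4

Put $\eta=(\log W)^{-1/2}$, $J=\lceil\ell W\log H\rceil$ and $D=P_J$. Define the small and large blocks by
$$\mathcal J_0=\{j:T\le P_j\le H^{1/\sqrt W}\},\qquad\mathcal J_1=\{j:H^{W^2}\le P_j\le H^{W^3}\}.$$
On each of these sets, take probability weights $w_j$ proportional to $1/j$. Then
$$w_j\asymp\eta^2/j,\qquad\sum_jjw_j^2\ll\eta^2.\tag{6.1}$$
Put $j'=j$ for $j\in\mathcal J_0$, and $j'=j-J$ for $j\in\mathcal J_1$. We view $f$ as a function on $\Omega$ that does not depend on $z$.

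### Step 1: using multiplicativity

Let $\delta_p=1-|f(p)|$. The standard upper bound for sums of nonnegative multiplicative functions gives $S(x,H)\ll\exp(-\sum_{p\le x}\delta_p/p)$. We may therefore assume that $\sum_{p\le x}\delta_p/p\le1/\eta$.

We claim that, for either set of blocks and on any range $z\asymp x$,
$$\Big\|\sum_jw_jM_{j'}^*M_jf-f\Big\|\ll\eta.\tag{6.2}$$
By multiplicativity,
$$|M_{j'}^*M_jf-\nu_{j'}f|(n)\le\mathbb E_{p\in\mathcal P_{j'},\,q\in\mathcal P_j}\,p1_{p\mid n}\big(\delta_p+\delta_q+2\cdot1_{p^2\mid n}+2\cdot1_{pq\mid n}\big).$$
The last two terms are negligible in $L^2$, since they have negligible mean and moderate fourth moment.

For bounded $c_p$, the sum $\sum_jw_j\mathbb E_{p\in\mathcal P_{j'}}c_p\,p1_{p\mid n}$ has variance $O(\eta^2)$, by the Turán–Kubilius inequality and (6.1). So $\sum_jw_j\nu_{j'}=1+O(\eta)$ in $L^2$. The same variance bound applies to the terms with $\delta_p+\delta_q$, whose mean is $\ll\eta^2\sum_{p\le x}\delta_p/p\le\eta$. This proves (6.2).

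### Step 2: choosing the test function

Among $g\in\mathcal S$ supported in $[x,2x]$, choose one that maximizes
$$\operatorname{Re}\langle f,g\rangle-\eta^{1/3}\|g\|^2$$
to within $\eta$. Then
$$\operatorname{Re}\langle f,g\rangle\ge S(x,H)-O(\eta^{1/3}).\tag{6.3}$$

For $j\in\mathcal J_0$, put $\Delta_j=(M_j^*-M_j^\sharp)M_jg$. By (4.1), $\|\Delta_j\|^2\ll j$. For $i\ne j$, expand $\langle\Delta_i,\Delta_j\rangle$ into four inner products. By (4.1) and Proposition 4.2(a),(b), they agree up to negligible errors, so $\langle\Delta_i,\Delta_j\rangle\approx0$. Thus (6.1) gives $\|\sum w_j\Delta_j\|\ll\eta$.

Together with (6.2), this shows that
$$g'=\sum_{j\in\mathcal J_0}w_jM_j^\sharp M_jg\in\mathcal S$$
satisfies $\langle f,g'\rangle=\langle f,g\rangle+O(\eta)$. Truncating $g'$ to $[x,2x]$ changes this by $O(1/\ell)$. The choice of $g$ therefore forces $\|g'\|^2\ge\|g\|^2-O(\eta^{2/3})$.

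By (4.4), some $M=M_j$ with $j\in\mathcal J_0$ satisfies $\|Mg\|^2\ge\|g\|^2-O(\eta^{2/3})$. Fix this $M$ and the corresponding $P$. Take $v$ from Lemma 5.1 and put $g_1=M^\ell v$. Then $g_1$ is supported on $z\asymp x$, and
$$\|g-g_1\|\ll\eta^{1/3}.\tag{6.4}$$

### Step 3: moving to scale $Dx$

For $j\in\mathcal J_1$, put
$$v_j=M_{j'}v,\qquad\Phi_j=M_j^*M^\ell v_j=M_j^*M_{j'}g_1,\qquad\Psi_j=M^\ell M_j^\sharp v_j.$$
Both $\Phi_j$ and $\Psi_j$ are supported on $z\asymp Dx$.

Consider any field obtained from $v$ by at most $99m$ applications of $M$ and boundedly many other operators $M_i$ or $M_i^\sharp$. Its width is at least
$$P^mH^{-O(W^3)}\ge H^{W^4/2}.$$
This exceeds every fixed power of $H^{W^3}$. So all parts of Proposition 4.2 apply to these fields, for all blocks.

In particular, $M_j^\sharp M_{j'}v\approx M_{j'}M_j^\sharp v$. We can also commute $M_j^\sharp$ past all $\ell$ copies of $M$, since this only requires width $2P^{C_2+1}=o(H)$. Hence
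$$\Psi_j\approx M_{j'}M_j^\sharp g_1.\tag{6.5}$$
By (4.1), (4.2), (4.4) and $\|g_1\|\ll1$, we obtain
$$\|\Phi_j-\Psi_j\|^2\ll j.\tag{6.6}$$

Now let $i\ne j$ lie in $\mathcal J_1$. We have the exact identities
$$\begin{aligned}
\langle\Phi_i,\Phi_j\rangle&=\langle M^\ell M_jv_i,\ M^\ell M_iv_j\rangle,\\
\langle\Phi_i,\Psi_j\rangle&=\langle M^\ell v_i,\ M^\ell M_iM_j^\sharp v_j\rangle,\\
\langle\Psi_i,\Psi_j\rangle&=\langle M^\ell M_i^\sharp v_i,\ M^\ell M_j^\sharp v_j\rangle,
\end{aligned}$$
and the symmetric identity for $\langle\Psi_i,\Phi_j\rangle$.

Apply Lemma 5.2 to each of them. The fields lie in $2^{10m}\mathcal S$, so each error is $O(2^{20m}2^{-40m})$. Once $\ell$ is replaced by $r\le99m$, Proposition 4.2 shows that all four inner products are
$$\approx\langle M_i^\sharp M^rv_i,\ M_j^\sharp M^rv_j\rangle.$$
The main terms therefore cancel, and
$$\langle\Phi_i-\Psi_i,\Phi_j-\Psi_j\rangle\ll2^{-20m}.$$
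With (6.1) and (6.6), this gives
$$\Big\|\sum_{j\in\mathcal J_1}w_j(\Phi_j-\Psi_j)\Big\|\ll\eta.\tag{6.7}$$

### Step 4: conclusion

Put $g_2=\sum_{j\in\mathcal J_1}w_jM_{j'}M_j^\sharp g$. This field lies in $\mathcal S$ and is supported in $[Dxe^{-1/\ell},2Dxe^{1/\ell}]$. Therefore
$$|\langle f,g_2\rangle|\le S(Dx,DH)+O(1/\ell).$$
By (6.4), (6.5), (4.2) and (4.4), we have $\|g_2-\sum w_j\Psi_j\|\ll\eta^{1/3}$. Using (6.7), then (6.2), and then (6.4), we find
$$\langle f,g_2\rangle=\sum_jw_j\langle M_{j'}^*M_jf,g_1\rangle+O(\eta^{1/3})=\langle f,g\rangle+O(\eta^{1/3}).$$
By (6.3), $S(Dx,DH)\ge S(x,H)-O(\eta^{1/3})$. This contradicts the choice of our sequence of counterexamples, and proves Theorem 4. ∎

## 7. Proofs of Theorems 1 and 2

We use the following result of [14] (Theorem 1.5 there, in the nilsequence form of its Section 4): for fixed $0<\theta<1/2$, the first conclusion of Theorem 1 holds uniformly for $X^\theta\le H\le X^{1-\theta}$.

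By Fubini's theorem, for $1\le L'\le|I|$,
$$\|f\|_I\ll\frac1{|I|}\int_I\|f\|_{(z,z+L']}\,dz+\frac{L'}{|I|}.\tag{7.1}$$
The same holds with intervals $I_z$ of length $\asymp L'$ in place of $(z,z+L']$.

**Proof of Theorem 1.** By (7.1), it suffices to show that $S(X,H_0)\to0$ whenever $H_0\to\infty$ and $H_0\le\log X$.

Fix a large $R$. Put $y=\log(X/H_0)$, and write $h_k=\log H_k$ and $x_k=e^yH_k$. As long as $y/h_k\ge R$, apply Theorem 4 to $(x_k,H_k)$ with
$$W_k=\min(h_k,\ y/h_k)^{1/7}.$$
This produces $H_{k+1}$ with $W_kh_k\le h_{k+1}\le2W_kh_k$.

While $h_k\le\sqrt y$, we have $\log h_{k+1}\ge\frac87\log h_k$. Afterwards, $\log(y/h_{k+1})\le\frac67\log(y/h_k)$. The losses are therefore bounded by two geometric series:
$$\sum_k(\log W_k)^{-1/6}\ll(\log\log H_0)^{-1/6}+(\log R)^{-1/6}.$$

When the process stops, $y/R<h_k\le y$. Hence $x_k^{1/(R+1)}\le H_k\le x_k^{1/2}$. The result of [14], together with (7.1) for $L'=H_k^{1/2}$, gives $S(x_k,H_k)=o(1)$. Thus
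$$\limsup_{X\to\infty}S(X,H_0)\ll(\log R)^{-1/6}.$$
Letting $R\to\infty$ proves the first assertion. The second follows from the inverse theorem for the Gowers norms [7], exactly as in [14]. ∎

**Proof of Theorem 2.** Tao [18, Theorem 1.8] proved that the logarithmic Chowla and Sarnak conjectures for $\lambda$ follow from the estimates
$$\sum_{X/\omega\le n\le X}\frac{\|\lambda\|_{U^k[n,n+H]}}n=o_{H\to\infty}(\log\omega)\qquad(2\le H\le\omega\le X),$$
for all $k$. These follow from Theorem 1 by dyadic decomposition. For the terms with $n\le H$, first use (7.1) with $L'=H^{1/2}$. This gives parts (1) and (2) for $\lambda$.

The statement on sign patterns follows by expanding $\prod_i(1\pm\lambda(n+i))$. For $\mu=\lambda\mu^2$, approximate $\mu^2$ in mean by periodic sequences.

Frantzikinakis [1, Theorem 1.8] proved the conclusion of (3) along any sequence of intervals $[1,N_j]$ on which $f_1$ admits logarithmic correlations and has vanishing Host–Kra seminorms. The $2^k$th power of the $k$th seminorm is the limit of the cubic correlations averaged along any Følner sequence [1, §2]. It therefore equals
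$$\lim_{H\to\infty}\lim_{j\to\infty}\mathbb E^{\log}_{n\le N_j}\|f_1\|_{U^k[n,n+H]}^{2^k},$$
which is zero by Theorem 1. Every sequence $N_j\to\infty$ has a subsequence on which the correlations exist, so (3) follows. ∎

## 8. Proof of Theorem 3

We combine Theorem 1 with the entropy decrement argument of [17, 19].

Choose a $\mathbb Q$-basis $\theta_0=1,\theta_1,\dots,\theta_r$ of the span of $1,\alpha_1,\dots,\alpha_k$. After splitting $n$ into residue classes, we may assume that $\alpha_i=L_i(\theta)$ for integer linear forms $L_i$. The form $L_1$ is not proportional to any other $L_i$. We may also assume that $\sum_p(1-|f_i(p)|)/p<\infty$ for each $i$, since otherwise $|f_i|$ has mean zero.

Let $\mathbf E$ be the limit of logarithmic averages along any nonprincipal ultrafilter. Put $c=\mathbf E\prod_if_i(\lfloor\alpha_in+\beta_i\rfloor)$. We must show that $c=0$. Let
$$\mathbf m(n)=(\lfloor\theta_jn\rfloor)_{0\le j\le r},\qquad Y_p(n)=\mathbf m(n)\bmod p\in[0,p)^{r+1}.$$
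By Weyl's theorem, the $Y_p$ are independent and uniformly distributed.

Fix a small $\epsilon>0$ and put
$$Z_p(n)=1_{n\bmod p<\epsilon p}\prod_if_i\big(p\lfloor L_i(\mathbf m(n))/p+\beta_i\rfloor\big).$$
Write $n=pn'+b$ with $0\le b<\epsilon p$. The $i$th floor equals $\lfloor\alpha_in'+\beta_i\rfloor$, and is coprime to $p$, outside a proportion $O(\epsilon+1/p)$ of the $n'$. For irrational $\alpha_i$ this follows from equidistribution. Otherwise $\alpha_i$ is a positive integer and $L_i(\mathbf m(n))=\alpha_in$, so it is immediate. By the dilation invariance of logarithmic averages,
$$\mathbf EZ_p=\epsilon c\prod_if_i(p)+O(\epsilon^2+1/p).\tag{8.1}$$

Let $C$ be a large integer. Let the finite-valued symbol $\omega(n)$ record $\mathbf m(n+1)-\mathbf m(n)$, together with the values $f_i(L_i(\mathbf m(n))+h)$ for $|h|\le C$, rounded to within $\epsilon^2$. Put
$$X_j=(\omega(n+h))_{0\le h<C2^{j+1}},\qquad\mathbf Y_j=(Y_p(n))_{p\le2^j}.$$
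The pair $(X_j,\mathbf Y_j)$ determines the value of $\mathbf Y_j$ at $n+C2^{j+1}$. Write $\mathbb H$ for entropy and $\mathbb I$ for mutual information. Stationarity and the independence of the $Y_p$ give
$$\tfrac12\mathbb H(X_{j+1}\mid\mathbf Y_j)\le\mathbb H(X_j\mid\mathbf Y_j)\le\mathbb H(X_j\mid\mathbf Y_{j-1})-\sum_{2^{j-1}<p\le2^j}\mathbb I(X_j;Y_p).$$
Divide by $2^j$ and sum. With $j(p)=\lceil\log_2p\rceil$, we get $\sum_p\mathbb I(X_{j(p)};Y_p)/p<\infty$. So there is a sequence of primes along which $\mathbb I(X_{j(p)};Y_p)\to0$ and all $|f_i(p)|\to1$.

The pair $(X_{j(p)},Y_p)$ determines $Z_p(n+C2^{j(p)})$ up to $O(\epsilon^2)$. By Pinsker's inequality, along our sequence we may replace $Y_p$ by an independent uniform variable. Thus $\mathbf EZ_p$ equals
$$\mathbf E\,\mathbb E_{y\in[0,p)^{r+1}}1_{y_0<\epsilon p}\prod_if_i\Big(L_i(\mathbf m(n))-L_i(y)+p\lfloor L_i(y)/p+\beta_i\rfloor\Big)+O(\epsilon^2)+o(1).$$

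Split the range of $y$ into $O(1)$ convex sets on which all the floors are constant, and merge factors whose forms are proportional. We now have bounded functions of pairwise nonproportional forms. By the generalized von Neumann theorem [6, Proposition 7.1], the inner average is $o(1)$ whenever $f_1$ has $U^{k+1}$ norm $o(1)$ on an interval of length $\asymp p$ around $L_1(\mathbf m(n))=\alpha_1n+O(1)$. By Theorem 1, this holds outside a set of $n$ of upper logarithmic density $o(1)$.

Comparing with (8.1) gives $|c|\ll\epsilon$, so $c=0$.

Finally, Frantzikinakis's conjecture asserts that for real $f_i$ and rationally independent $1,\alpha_1,\dots,\alpha_k$, the logarithmic mean of $\prod_i f_i(\lfloor\alpha_in\rfloor)$ is the product of the means of the $f_i$. If some $f_i$ is non-pretentious, it has mean zero, and we have just shown that the correlation vanishes. If all the $f_i$ are pretentious, the assertion is [20, Lemma 4.3]. ∎

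## References

For background on the Furstenberg systems of multiplicative functions, see [2, 3].

1. N. Frantzikinakis, *Ergodicity of the Liouville system implies the Chowla conjecture*, Discrete Analysis 2017:19.
2. N. Frantzikinakis, B. Host, *The logarithmic Sarnak conjecture for ergodic weights*, Ann. of Math. 187 (2018).
3. N. Frantzikinakis, B. Host, *Furstenberg systems of bounded multiplicative functions and applications*, arXiv:1804.08556.
4. B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).
5. B. Green, T. Tao, *An arithmetic regularity lemma, an associated counting lemma, and applications*, in *An Irregular Mind* (2010).
6. B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).
7. B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).
8. J. Kahn, N. Linial, A. Samorodnitsky, *Inclusion-exclusion: exact and approximate*, Combinatorica 16 (1996).
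9. N. Linial, N. Nisan, *Approximate inclusion-exclusion*, Combinatorica 10 (1990).
10. K. Matomäki, M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).
11. K. Matomäki, M. Radziwiłł, X. Shao, T. Tao, J. Teräväinen, *Higher uniformity of arithmetic functions in short intervals II. Almost all intervals*, arXiv:2411.05770.
12. K. Matomäki, M. Radziwiłł, T. Tao, *An averaged form of Chowla's conjecture*, Algebra Number Theory 9 (2015).
13. K. Matomäki, M. Radziwiłł, T. Tao, *Fourier uniformity of bounded multiplicative functions in short intervals on average*, arXiv:1812.01224.
14. K. Matomäki, M. Radziwiłł, T. Tao, J. Teräväinen, T. Ziegler, *Higher uniformity of bounded multiplicative functions in short intervals on average*, Ann. of Math. 197 (2023).
15. OpenAI, *Ordinary two-point correlations of multiplicative functions*, preprint, September 2026.
16. C. Pilatte, *Improved bounds for the Fourier uniformity conjecture*, arXiv:2604.26564.
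17. T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).
18. T. Tao, *Equivalence of the logarithmically averaged Chowla and Sarnak conjectures*, arXiv:1605.04628.
19. T. Tao, J. Teräväinen, *The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures*, Duke Math. J. 168 (2019).
20. J. Teräväinen, A. Walker, *On a Bohr set analogue of Chowla's conjecture*, arXiv preprint, March 2023.
21. M. Walsh, *Phase relations and pyramids*, arXiv:2304.09792.
22. M. Walsh, *Stability under scaling in the local phases of multiplicative functions*, arXiv:2310.07873.
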